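# The multifractal spectrum of multiple ergodic averages

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Hausdorff dimension of every level set of the multiple ergodic averages $\frac1n\sum_{k\le n}\Phi(T^{p_1(k)}x,\dots,T^{p_\ell(k)}x)$. Here $\Phi$ is any continuous function, the $p_i$ are polynomials, and $T$ is a mixing subshift of finite type or a mixing conformal repeller. This solves the problem of Fan, Liao and Ma. For double averages on a full shift we give the spectrum in closed form and prove that it is analytic for all Hölder data. For the triple averages along $k,2k,3k$ we show that analyticity can fail even for a locally constant function.

## 1. Introduction

### Previous results

Fan, Liao and Ma [FLM] asked for the Hausdorff dimension of the level sets of the Furstenberg averages $\frac1n\sum_{k\le n}\Phi(T^kx,T^{2k}x,\dots,T^{\ell k}x)$ on a shift space; see also [Ki, PSSS, Fa]. For $\ell=1$ the answer is classical [FFW, BSS]. For $\ell\ge2$, the best results known to me are the following.

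- [FLM] treats the products $x_kx_{2k}\cdots x_{\ell k}$ on $\{\pm1\}^{\mathbb N}$.
- Building on Kenyon, Peres and Solomyak [KPS], Fan, Schmeling and Wu [FSW] treat $\varphi(x_k,x_{qk},\dots,x_{q^{\ell-1}k})$ on a full shift and prove that the pressure is analytic; see also [PS]. Fan, Liao and Wu [FLW], following Liao and Rams [LR1], extend this to linear cookie-cutters.
- [PSSS] and [BHLL] compute dimensions of closed sets defined by constraints such as $x_kx_{2k}x_{3k}=0$. The paper [LR2] treats normal sequences with a given frequency of $x_kx_{2k}=1$.

In these results $\Phi$ reads one symbol from each argument, so the integers split into independent orbits. Dependence on two consecutive symbols, a Markov constraint or a nonlinear map couples $n$ to $n+1$ and destroys the splitting. The general case is described as open in [FSW] and [Fa].

### Setting

Let $X\subset A^{\mathbb N_0}$ be a mixing subshift of finite type with shift $T$. Write $x|n=x_0\cdots x_{n-1}$, and $S_n$ for Birkhoff sums.

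For continuous $\psi:X\to(0,\infty)$, let $\dim_\psi$ be the Hausdorff dimension defined by cylinder covers, where $[w]$ has diameter $\exp(-\max_{[w]}S_{|w|}\psi)$. For $\psi=1$ this is Bowen's entropy. If $\pi$ is a Markov coding of a mixing $C^{1+\gamma}$ conformal repeller and $\psi$ is the logarithm of the expansion rate, then $\dim_H E=\dim_\psi\pi^{-1}E$ for every subset $E$ [Pe, BS]. So our results cover these repellers, including nonlinear cookie-cutters.

Let $p_1,\dots,p_\ell$ be nonconstant polynomials with $p_i(\mathbb N)\subset\mathbb N_0$. After adding a dummy variable we may assume $p_1(k)=k$. We regard $\psi$ as a function of the first coordinate of $X^\ell$. For $f$ on $X^\ell$ put
$$f_k(x)=f(T^{p_1(k)}x,\dots,T^{p_\ell(k)}x).$$
For continuous $\Phi:X^\ell\to\mathbb R^d$ and a probability measure $\eta$ on $X^\ell$, put
$$E_\Phi(\alpha)=\Big\{x:\tfrac1n\sum_{k\le n}\Phi_k(x)\to\alpha\Big\},\qquad G(\eta)=\bigcap_{f\in C(X^\ell)}E_f(\eta(f)).$$

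Our partition function is an iterated $\ell^1(\ell^2(\cdots\ell^N))$ norm. Given $f\in C(X^\ell)$ and $N$, define on admissible words
$$Z(w)=\max_{x\in[w]}\exp\sum_{k=1}^N\frac{f_k(x)}k\quad(|w|=N),\qquad Z(w)=\Big(\sum_aZ(wa)^n\Big)^{1/n}\quad(|w|=n-1<N).$$
Let $Z_N(f)$ be the value at the empty word.

### Results

**Theorem A.** For every $f\in C(X^\ell)$ the limit
$$P(f)=\lim_{N\to\infty}\frac{\log Z_N(f)}{\log N}$$
exists. For probability measures $\eta$ on $X^\ell$ put $\mathfrak h(\eta)=\inf_f\,(P(f)-\eta(f))$, and let $\mathcal M=\{\eta:\mathfrak h(\eta)>-\infty\}$.

1. $\mathcal M$ is compact and convex, $0\le\mathfrak h\le\log|A|$ on $\mathcal M$, and $P(f)=\max_{\eta\in\mathcal M}(\mathfrak h(\eta)+\eta(f))$.
2. $G(\eta)\ne\emptyset$ if and only if $\eta\in\mathcal M$. In that case $\dim_\psi G(\eta)=\mathfrak h(\eta)/\eta(\psi)$.
3. $E_\Phi(\alpha)\neq\emptyset$ if and only if $\alpha\in\mathcal M(\Phi):=\{\eta(\Phi):\eta\in\mathcal M\}$. For every such $\alpha$,
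$$\dim_\psi E_\Phi(\alpha)=\max\Big\{\frac{\mathfrak h(\eta)}{\eta(\psi)}:\eta\in\mathcal M,\ \eta(\Phi)=\alpha\Big\}.$$
This number is the unique root $t$ of $\inf_{s\in\mathbb R^d}P(\langle s,\Phi-\alpha\rangle-t\psi)=0$.

Proposition 4 approximates $P(f)$ by a finite-dimensional concave maximization, with an explicit error.

**Theorem B.** Let $X$ be a full shift and let the times be $(k,qk)$, with $q\geq2$. Put $\sigma=T\times T^q$, and write $\eta_1,\eta_2$ for the marginals of $\eta$.

1. $\mathcal M$ consists of the $\sigma$-invariant $\eta$ with $\eta_1=\frac1q\sum_{i<q}T^i_*\eta_2$. On this set, in terms of Kolmogorov–Sinai entropy,
$$\mathfrak h(\eta)=\tfrac1q\big(h_\eta(\sigma)-h_{\eta_1}(T)\big).$$
2. $P$ is real-analytic on every finite-dimensional space of Hölder functions. If $\Phi$ and $\psi$ are Hölder, then $\alpha\mapsto\dim_\psi E_\Phi(\alpha)$ is real-analytic on the interior of $\mathcal M(\Phi)$.

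**Theorem C.** For the times $(k,2k,3k)$ there are a full shift $X$ and a locally constant $\Phi:X^3\to\mathbb R$ such that $s\mapsto P(s\Phi)$ is not differentiable. With $\psi=1$, the spectrum of $\Phi$ is affine on a nontrivial interval and is not analytic on the interior of $\mathcal M(\Phi)$.

Thus, on full shifts, Furstenberg averages of length $\ell$ have analytic spectra for all Hölder functions if and only if $\ell\le2$.

The main idea is to tile almost all of $\mathbb N$ by copies of one finite set that is almost invariant under both addition and multiplication. This is a Rokhlin lemma in the spirit of [OW], obtained here from a character $n\mapsto n^{2\pi i\xi}$. The iterated norm and the averaging over scales are modelled on [KPS, PSSS] and on weighted pressure [FH]. Theorem C uses Gács's theorem on noisy cellular automata [Ga].

## 2. Tiles

Choose $\tau\ge0$ so that any two admissible words can be joined by a word of any length at least $\tau$. For a full shift take $\tau=0$. A *pattern* on $S\subset\mathbb N_0$ is the restriction to $S$ of a point of $X$. Patterns on sets at mutual distance greater than $\tau$ have a common extension, and we always take the lexicographically least one. Let $\operatorname{var}_jf$ be the largest oscillation of $f$ on a product of cylinders of length $j$.

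Let $c_i$ be the leading coefficient of $p_i$. Let $\Delta$ be the finite set consisting of the slopes of the linear $p_i$ and the rational numbers of the form $(c_i/c_{i'})^{1/d}$ with $\deg p_i=\deg p_{i'}=d\ge2$.

**Lemma 1.** There are a constant $C_0$ and sets $D_R\subset\mathbb N$ of density zero, increasing in $R$, with the following property. If $k,k'\notin D_R$ and $p_i,p_{i'}$ are nonlinear, then

- $|p_i(k)-k'|>R$;
- $|p_i(k)-p_{i'}(k')|\le R$ implies $|k'-\lambda k|\le C_0$ for some $\lambda\in\Delta$.

*Proof.* Consider the solutions of $|p_i(k)-p_{i'}(k')|\le R$, allowing also $i'=1$. If the degrees differ, the argument of the polynomial of lower degree ranges over a set of density zero. Put this set in $D_R$.

If both degrees equal $d\ge2$, taking $d$-th roots gives $k'=\lambda k+\beta+o(1)$. Here $\lambda=(c_i/c_{i'})^{1/d}$ and $\beta$ does not depend on $R$. If $\lambda$ is irrational, the possible $k$ have density zero by Weyl's theorem, and we put them in $D_R$. Otherwise $\lambda\in\Delta$, and $|k'-\lambda k|\le|\beta|+1$ with finitely many exceptions, which we also put in $D_R$. ∎

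Fix multiplicatively independent integers $\gamma_1,\dots,\gamma_r\ge2$, with $r\ge1$, that generate a group containing $\Delta$. Suitable primes will do. A *model* is a pair of positive integers $(j,L)$ with $L\ge j^2$. Put
$$F=\{\gamma_1^{e_1}\cdots\gamma_r^{e_r}:0\le e_i<j\},\qquad Q_{m,g}=[gLm,\,gL(m+1)),\qquad Q_m=\bigcup_{g\in F}Q_{m,g}.$$
We call $Q_m$ a *tile* and the integer intervals $Q_{m,g}$ its *layers*. We only use large $m$, so the layers are disjoint and ordered by $g$. The *block* $B_{m,g}$ is $Q_{m,g}$ without its last $\tau$ points.

Call $k=gLm+i$ *interior* if $g\Delta\subset F$ and $C_1j\le i<gL-C_1j$. Its *windows* are the intervals $[p_a(k),p_a(k)+j)$, $1\le a\le\ell$. Choose $C_1$, independently of the model, so large that for every interior $k$:

- the windows of the linear polynomials lie in blocks of the same tile;
- the $C_0$-neighbourhood of $\lambda k$ lies in the same tile, for each $\lambda\in\Delta$.

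The proportion of non-interior points of $Q_{m,g}$, averaged over $g\in F$, is $O(1/j)$. The *support* $\Sigma_m$ of the tile is the union of its blocks and the windows of its interior points.

**Lemma 2.** Consider two disjoint tiles, from models with $j,j'\le J$. If both avoid $D_{J+\tau}$, their supports are at distance greater than $\tau$.

*Proof.* For two blocks this holds by definition. For a block and a nonlinear window it is the first assertion of Lemma 1. If nonlinear windows of interior points $k,k'$ were within distance $\tau$, the second assertion would put $k'$ in the tile of $k$. ∎

The points of $\Sigma_m$ are the values at $m$ of a fixed finite family of polynomials. Any two of these differ by a constant or drift apart as $m\to\infty$. Hence, for all large $m$, the patterns on $\Sigma_m$ form one and the same finite set $\Omega$.

For $\omega\in\Omega$, let $\omega_g$ be its word on $B_{m,g}$, and let $\omega_{<g}=(\omega_{g'})_{g'<g}$. Fix a point in each cylinder of length $j$. The windows of an interior $k$ then determine a point of $X^\ell$. Assign one fixed point of $X^\ell$ to all non-interior $k$. Let $e_g(\omega)$ be the average of the resulting point masses over $k\in Q_{m,g}$; it does not depend on $m$.

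For a probability $\rho$ on $\Omega$ put
$$e(\rho)=\frac1{|F|}\sum_{g\in F}\mathbb E_\rho\, e_g(\omega),\qquad h(\rho)=\frac1{|F|}\sum_{g\in F}\frac{H_\rho(\omega_g\mid\omega_{<g})}{gL}.$$
The map $e$ is affine. The function $h$ is continuous and concave, with values in $[0,\log|A|]$.

**Lemma 3.** (a) Let $I,J$ be arcs of $\mathbb R/\mathbb Z$ and let $1\le\xi\le\zeta$. As $n\to\infty$, the proportion of $m\le n$ with $\xi\log(Lm)\in I$ and $\zeta\log(Lm)\in J$ is
$$|I||J|+O(1/\xi+\xi/\zeta)+o(1).$$
The implied constant is absolute, and the $o(1)$ is uniform in the arcs. Without the second condition the proportion is $|I|+O(1/\xi)+o(1)$.

(b) For every model and $\varepsilon\in(0,1)$ there are an arc $I$ of length $(1-\varepsilon)/|F|$ and arbitrarily large $\xi$ such that the tiles $Q_m$, with $m$ large and $\xi\log(Lm)\in I$, are disjoint.

*Proof.* (a) The real solutions in $[1,n]$ form $O_\zeta(\log n)$ intervals. So, up to $o(1)$, the proportion equals
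$$\int_0^\infty e^{-t}1_I(c-\xi t)1_J(c'-\zeta t)\,dt$$
for some $c,c'$. The function $1_J(c'-\zeta t)-|J|$ has a primitive bounded by $1/\zeta$, and $e^{-t}1_I(c-\xi t)$ has variation $O(\xi)$. Integration by parts replaces $1_J$ by $|J|$ with error $O(\xi/\zeta)$. A second integration by parts replaces $1_I$ by $|I|$ with error $O(1/\xi)$.

(b) For $g=\prod\gamma_i^{e_i}$ put $\theta_g=\sum e_ij^{-i}$. These numbers are the distinct multiples of $1/|F|$ in $[0,1)$. The $\log\gamma_i$ are rationally independent. By Kronecker's theorem there are arbitrarily large $\xi$ such that $\xi\log g$ is within $\varepsilon/(4|F|)$ of $\theta_g$ modulo 1, for all $g\in F$.

Take $I=|F|^{-1}[\varepsilon/2,1-\varepsilon/2]$. For the stated $m$, every $y\in Q_{m,g}$ satisfies $\xi\log y\in\theta_g+(0,1/|F|)$ modulo 1. So layers with different $g$ are disjoint. Layers with the same $g$ and different $m$ are always disjoint. ∎

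## 3. The pressure

Gibbs' inequality says that
$$\frac1n\log\sum_a e^{ny_a}=\max_p\Big(\frac1nH(p)+\sum_a p_ay_a\Big).$$
Let $H_n(\mu)$ be the entropy of $x|n$ under $\mu$. Backward induction on the length of words gives
$$\log Z_N(f)=\max_\mu\sum_{n=1}^N\frac{H_n(\mu)-H_{n-1}(\mu)+\mu(f_n)}{n},\tag{1}$$
where $\mu$ ranges over all probability measures on $X$.

**Proposition 4.** The limit $P(f)$ exists. There is a constant $C$ such that, for every $f$ and every model,
$$\Big|P(f)-\max_\rho\big(h(\rho)+e(\rho)(f)\big)\Big|\le\operatorname{var}_jf+\frac{C(1+\|f\|_\infty)}j .\tag{2}$$

*Proof.* Fix a model and $\varepsilon>0$. Take the tiles of Lemma 3(b), with $\xi\ge|F|/\varepsilon$, and discard those that meet $D_{j+\tau}$. The set $U$ of remaining indices has upper and lower density $(1+O(\varepsilon))/|F|$. So, for large $N$,
$$\sum_{m\in U,\ m\le N}\frac{|F|}m=(1+O(\varepsilon))\log N.\tag{3}$$
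For each $g$, the set $\bigcup_{m\in U}Q_{m,g}$ has the same upper and lower density as $U$. Hence the complement of the blocks has upper density $O(\varepsilon+1/j)$.

Given $\mu$, let $\rho_m$ be the law of the pattern on $\Sigma_m$. Subadditivity of entropy gives
$$H_n(\mu)\le\sum_{m\in U,\ g:\ Q_{m,g}\subset[0,n)}H_{\rho_m}(\omega_g\mid\omega_{<g})+O(\varepsilon+1/j)\,n+o(n).$$
If the patterns on different supports are independent, then $H_n(\mu)$ is also at least the displayed sum.

By partial summation, the entropy part of (1) is $\sum_{n\le N}H_n(\mu)/(n(n+1))+O(1)$. Moreover,
$$\sum_{n\ge gL(m+1)}\frac1{n(n+1)}=\frac1{gL(m+1)},\qquad \frac1k=\frac{1+O(1/m)}{gLm}\quad(k\in Q_{m,g}).$$
Indices $m$ within a bounded factor of $N$ contribute $O(1)$ in total. So, uniformly in $\mu$, the sum in (1) is at most
$$\sum_{m\in U,\ m\le N}\frac{|F|}m\big(h(\rho_m)+e(\rho_m)(f)\big)+(\delta+o(1))\log N,$$
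where $\delta=\operatorname{var}_jf+O\big((1+\|f\|_\infty)(\varepsilon+1/j)\big)$. For independent patterns the reverse bound holds with $-\delta$ in place of $\delta$.

By Lemma 2 we may choose independent patterns with any common law $\rho$. Use (3) and let $\varepsilon\to0$. Then every limit point of $\log Z_N(f)/\log N$ satisfies (2). Letting $j\to\infty$ shows that there is only one limit point. ∎

## 4. Proof of Theorem A

To obtain exact convergence of the averages we must use larger and larger tiles. An abrupt change of model at time $n$ would spoil a positive proportion of the terms up to $n$, so we change gradually.

Take models $(j_s,L_s)$ with $j_1<j_2<\cdots$, and let $F_s$ be the corresponding sets $F$. Tiles of the $s$-th model have *type* $s$. Given a family of tiles, let $d_{s,g}(n)$ be the proportion of $[0,n)$ covered by those $g$-layers of type $s$ that lie in $[0,n)$.

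**Lemma 5.** There are a family of disjoint tiles, with supports at mutual distance greater than $\tau$, and functions $s(n)\to\infty$ and $t(n)\in[0,1]$, such that, with $s=s(n)$ and $t=t(n)$,
$$\sum_{g\in F_s}\Big|d_{s,g}(n)-\frac t{|F_s|}\Big|+\sum_{g\in F_{s-1}}\Big|d_{s-1,g}(n)-\frac{1-t}{|F_{s-1}|}\Big|\longrightarrow0.\tag{4}$$
The function $s(n)$ can be made to grow as slowly as we wish.

*Proof.* Put $\delta_s=1/(s|F_s|)$. Apply Lemma 3(b) with $\varepsilon=1/(s+1)$ to obtain $I_s$ and $\xi_s\ge1/\delta_s$. Call the resulting tiles *candidates* if they avoid $D_{j_{s+1}+\tau}$. This condition removes a set of indices of density zero.

By Kronecker's theorem choose $\zeta_s\ge\max_{i\le s}\xi_i/\delta_s$ such that $\zeta_s\log g$ is within $\delta_s$ of an integer for all $g\in F_s$. For a rapidly increasing sequence $N_s$, with $N_{s+1}>N_s^2$, put
$$t_s(y)=\min\Big(1,\max\Big(0,\frac{\log y}{\log N_s}-1\Big)\Big),\qquad O_s=\{y\ge1:\{\zeta_s\log y\}<t_s(y)\},$$
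where the inner braces denote the fractional part. Then $[N_s^2,\infty)\subset O_s\subset(N_s,\infty)$. Keep a candidate of type $s$ if it is contained in $O_s\setminus O_{s+1}$.

The kept tiles are disjoint, and there are finitely many of each type. Lemma 2 separates supports of equal or consecutive types. The other supports are separated if $N_{s+2}$ lies far beyond all supports of type $s$.

For $\sqrt{N_s}\le n<\sqrt{N_{s+1}}$ set $s(n)=s$ and $t=t(n)=t_s(n)$. In the rest of the proof $s$ is fixed, and $o(1)$ refers to $N_s\to\infty$, uniformly in $n$ and $N_{s+1}$.

Let $s'\in\{s-1,s\}$ and $g\in F_{s'}$. Up to $o(1)$, the number $d_{s',g}(n)$ is the proportion of indices $m\le n/(gL_{s'})$ whose tile of type $s'$ is kept. We may ignore $m\le n/\log N_s$. For the other $m$, every point $y$ of the tile satisfies:

- $y\in O_{s-1}\setminus O_{s+1}$ and $t_s(y)=t+o(1)$;
- $\zeta_s\log y$ is within $\delta_s+o(1)$ of $\vartheta=\{\zeta_s\log(L_{s'}m)\}$, modulo 1.

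Suppose that $\vartheta$ is not within $2\delta_s$ of $0$, $t$ or $1$. Then a candidate of type $s$ is kept exactly when $\vartheta<t$, and a candidate of type $s-1$ exactly when $\vartheta>t$. Lemma 3(a) gives
$$d_{s,g}(n)=t|I_s|+O(\delta_s)+o(1),\qquad d_{s-1,g}(n)=(1-t)|I_{s-1}|+O(\delta_{s-1})+o(1).$$
For all sufficiently large $N_s$, the left side of (4) is therefore $O(1/s)$. ∎

**Proposition 6.** Let $\rho_s$ be laws for models with $j_s\uparrow\infty$, and suppose $e(\rho_s)\to\eta$ and $h(\rho_s)\to h$. Then there is a probability $\mu$ on $X$ such that $\mu(G(\eta))=1$ and $-\frac1n\log\mu[x|n]\to h$ almost everywhere. In particular $\dim_\psi G(\eta)\ge h/\eta(\psi)$.

*Proof.* Take the tiles of Lemma 5. On each support of type $s$ choose a pattern with law $\rho_s$, independently. Let $x$ be the common extension and $\mu$ its law.

Given $n$, call a layer *counted* if it has type $s(n)-1$ or $s(n)$ and lies in $[0,n)$. By (4), the blocks of the counted layers fill all but $o(n)$ of $[0,n)$, and so do their interior points. For $f\in C(X^\ell)$ put
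$$V_n=\sum_{\text{counted}}gL\,e_g(\omega)(f),\qquad W_n=-\sum_{\text{counted}}\log\rho(\omega_g\mid\omega_{<g}),$$
where $L,\rho,\omega$ are those of the tile containing the layer. Then $\sum_{k\le n}f_k(x)=V_n+o(n)$. By (4), $\mathbb EV_n/n\to\eta(f)$ and $\mathbb EW_n/n\to h$.

Grouped by tiles, each of $V_n$ and $W_n$ is a sum of at most $n$ independent terms. These are almost surely bounded by $1+\|f\|_\infty$ times a constant depending only on $s(n)$. Let $s(n)$ grow so slowly that this constant is eventually at most $n^{1/4}$. Hoeffding's inequality and the Borel–Cantelli lemma give $V_n/n\to\eta(f)$ and $W_n/n\to h$ almost surely. Using a countable dense set of $f$, we get $\mu(G(\eta))=1$.

The counted layers of a tile correspond to an initial segment of $F$. Hence $e^{-W_n}$ is the probability of the observed pattern on the counted blocks, and $\mu[x|n]\le e^{-W_n}$. Each such pattern extends to at most $e^{o(n)}$ words of length $n$. So the event $\mu[x|n]<e^{-W_n-\varepsilon n}$ has probability at most $e^{-\varepsilon n+o(n)}$, and Borel–Cantelli applies again.

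The last assertion is the mass distribution principle. ∎

**Lemma 7.** If $t\ge0$ and $P(f-t\psi)<0$, then $\dim_\psi E_f(0)\le t$. If $t=0$, then $E_f(0)=\emptyset$.

*Proof.* Use the numbers $Z(w)$ for $f-t\psi$ and $N$. Define a probability $\mu_N$ on words of length $N$ by $\mu_N[wa]=\mu_N[w]\,(Z(wa)/Z(w))^{|wa|}$. For $x\in X$ put
$$b_n=\log\mu_N[x|n]+t\sum_{k\le n}\psi_k(x).$$
By partial summation and telescoping,
$$\frac{b_N}{N+1}+\sum_{n\le N}\frac{b_n}{n(n+1)}=\sum_{n\le N}\frac{b_n-b_{n-1}}n\ge\sum_{k\le N}\frac{f_k(x)}k-\log Z_N(f-t\psi).$$
Put $c=-P(f-t\psi)/2>0$. Let $E_i$ be the set of $x$ for which the right side is at least $c\log N$ for all $N\ge i$. Then $E_f(0)\subset\bigcup_iE_i$. If $t=0$, then $b_n\le0$, so every $E_i$ is empty.

In general $b_n\le t\|\psi\|_\infty n$. Fix $i$ and $n_0$, and take $N$ large. Each $x\in E_i$ then has some $n\in[n_0,N]$ with $b_n\ge0$, and so
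$$\exp(-tS_n\psi(x))\le e^{t\|\psi\|_\infty}\mu_N[x|n].$$
The maximal cylinders among these are disjoint and cover $E_i$. The sum of the $t$-th powers of their diameters is at most $e^{t\|\psi\|_\infty}$. Since $n_0$ is arbitrary, $\dim_\psi E_i\le t$. ∎

*Proof of Theorem A.* The function $\mathfrak h$ is concave and upper semicontinuous by definition. By (2), for laws $\rho_s$ of models with $j_s\to\infty$,
$$e(\rho_s)\to\eta\quad\Longrightarrow\quad\limsup h(\rho_s)\le\mathfrak h(\eta).\tag{5}$$

Conversely, let $\eta\in\mathcal M$, and let $f^1,f^2,\dots$ be dense in $C(X^\ell)$. For $a\in[-s,s]^s$ write $f^a=\sum_{i\le s} a_if^i$. By the minimax theorem,
$$\max_\rho\Big(h(\rho)-s\sum_{i\le s}|e(\rho)(f^i)-\eta(f^i)|\Big)=\min_a\max_\rho\big(h(\rho)+e(\rho)(f^a)-\eta(f^a)\big).$$
By (2), the right side is at least $\mathfrak h(\eta)-1/s$ when $j=j_s$ is large enough. Since $h\le\log|A|$, the maximizers $\rho_s$ satisfy $e(\rho_s)\to\eta$. By (5), they also satisfy $h(\rho_s)\to\mathfrak h(\eta)$.

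Thus $0\le\mathfrak h(\eta)\le\log|A|$, and $\mathcal M=\{\mathfrak h\ge0\}$ is compact and convex. Proposition 6 shows that $G(\eta)\neq\emptyset$ and $\dim_\psi G(\eta)\ge\mathfrak h(\eta)/\eta(\psi)$.

Given $f$, take maximizers in (2) with $j\to\infty$, and pass to a subsequence along which $e(\rho)\to\eta$. By (5), $P(f)\le\mathfrak h(\eta)+\eta(f)$. The reverse inequality holds for all $\eta$ by definition. This proves part 1.

Suppose $t\ge0$ and $\mathfrak h(\eta)<t\eta(\psi)$. Choose $f$ with $P(f)-\eta(f)<t\eta(\psi)$, and apply Lemma 7 to $f+t\psi-\eta(f+t\psi)$. This gives $\dim_\psi G(\eta)\le t$. If $\eta\notin\mathcal M$ we may take $t=0$, so $G(\eta)=\emptyset$. This proves part 2.

By part 1 and the minimax theorem,
$$\inf_sP(\langle s,\Phi-\alpha\rangle-t\psi)=\max\{\mathfrak h(\eta)-t\eta(\psi):\eta\in\mathcal M,\ \eta(\Phi)=\alpha\},$$
with the value $-\infty$ if $\alpha\notin\mathcal M(\Phi)$. Lemma 7 now gives the emptiness assertion and the upper bound in part 3. The rest follows from part 2, because $G(\eta)\subset E_\Phi(\eta(\Phi))$. ∎

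## 5. Double averages: proof of Theorem B

We construct a Hölder fixed point of a nonlinear operator that relates scale $qn$ to scale $n$. For functions of first symbols, its equation reduces to the finite system of [FSW, FLW].

### Notation

Regard $Y=X^2$, with the map $\sigma$, as the full shift over $A\times A^q$. On either shift, let $\mathcal H_\epsilon$ be the Banach algebra of complex functions with norm $\|g\|_\infty+\sup_ne^{\epsilon n}\operatorname{var}_ng$.

For a word $w$, possibly empty, put $g_w(z)=S_{|w|}g(wz)$. Define the seminorms
$$I_n(g)=\sup_{w,w'}\operatorname{var}_n(g_w-g_{w'}).$$
They decrease in $n$, and $\operatorname{var}_{n+1}g\le I_n(g)\le2\sum_{i>n}\operatorname{var}_ig$.

For $u$ on $Y$ and a word $c$ over $A$, put
$$\mathcal L_c\phi(z)=\sum_We^{u_W(z)}\phi(Wz),\qquad\chi_c=\mathcal L_c1.$$
Here $W$ runs over the words with first component $c$. Thus $\mathcal L_{ac}=\mathcal L_c\mathcal L_a$. For real $u$, let $\pi_{c,z}(W)=e^{u_W(z)}/\chi_c(z)$. The definition of $I_n$ gives
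$$\operatorname{var}_n\log(\chi_c/\chi_{c'})\le I_n(u),\qquad\pi_{c,z}\ge e^{-I_n(u)}\pi_{c,z'}\quad\text{if }z|n=z'|n.\tag{6}$$

Changing $r$ consecutive letters of $W$ changes $u_W(z)$ by at most $I_0(u)+r\operatorname{var}_0u$. So, under $\pi_{c,z}$ and given all letters to the right of a block of length $r$, each possible content of that block has probability at least
$$\theta_r=|A|^{-qr}e^{-I_0(u)-r\operatorname{var}_0u}.\tag{7}$$

### Uniform estimates

**Lemma 8.** For each $C\ge1$ there are $\kappa,\delta,K>0$ with the following property. Let $N\ge1$, $\epsilon=\kappa/N$ and $E=\mathcal H_{2\epsilon}(Y)$. Suppose that $u$ is real and
$$I_0(u)\le C,\qquad I_{jN}(u)\le2\delta e^{-2\kappa j}\quad(j\ge1).\tag{8}$$
Then there are probability measures $\nu_x$ on $Y$, for $x\in X$, such that for every multiple $n$ of $N$,
$$\big\|\mathcal L_{x|n}\phi/\chi_{x|n}-\nu_x(\phi)\big\|_E\le Ke^{-3\epsilon n/2}\|\phi\|_E.\tag{9}$$

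*Proof.* We use a coupling recursion as in [BFG]. Put $a_0=1-e^{-C}$ and $a_j=2\delta e^{-2\kappa j}$ for $j\geq1$. Choose $\kappa$, and then $\delta\le1/2$, so small that
$$\sum_{i\ge0}a_ie^{3\kappa(i+1)/2}\le1-e^{-C}/2.$$

Let $\phi$ be real with $\|\phi\|_E\le1$. Put $\phi_t=\mathcal L_{x|tN}\phi/\chi_{x|tN}$ and $V_t(j)=\operatorname{var}_{jN}\phi_t$. The value $\phi_{t+1}(z)$ is the mean of $\phi_t(Wz)$, where $W$ consists of the last $N$ letters of a word with law $\pi_{x|(t+1)N,z}$. By (6),
$$V_{t+1}(j)\le V_t(j+1)+a_jV_t(0).$$
Iterating,
$$V_t(j)\le e^{-2\kappa(t+j)}+\sum_{i<t}a_{j+i}V_{t-1-i}(0).$$
Induction gives $V_t(0)\le2e^Ce^{-3\kappa t/2}$. Since $a_j\le e^{-2\kappa j}$, substitution then gives $V_t(j)=O_C(e^{-2\kappa j-3\kappa t/2})$.

The intervals spanned by the values of $\mathcal L_{x|n}\phi/\chi_{x|n}$ decrease with $n$, so they shrink to a point $\nu_x(\phi)$. This defines a positive normalized functional, and (9) follows. ∎

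Assume (8), and put $\Lambda u(x)=\log\nu_{Tx}(\chi_{x_0})$. The limit defining $\nu_x$ gives
$$\nu_{T^nx}\circ\mathcal L_{x|n}=e^{S_n\Lambda u(x)}\nu_x,\qquad(\Lambda u)_a(x)=\log\nu_x(\chi_a)\tag{10}$$
for every word $a$. By (6), the functions $\chi_a/\min\chi_a$ have $E$-norm $O_C(1)$. By (9),
$$\|\nu_x-\nu_{x'}\|_{E^*}=O_C(e^{-3\epsilon n/2})\quad\text{if }x|n=x'|n.\tag{11}$$

**Lemma 9.** Assume (8).

(a) $I_0(\Lambda u)\le I_0(u)$.

(b) $I_{jN}(\Lambda u)\le K'e^{-3\kappa j/2}$, where $K'$ depends only on $C$.

(c) For all $r\ge1$ and $\beta>0$ there is $n$ with $I_n(\Lambda u)\le I_r(u)+\beta$. It depends only on $r,\beta,C,|A|^q$ and a bound for $\operatorname{var}_0u$. In particular it does not depend on $N$.

*Proof.* Part (a) follows from (6) and (10). Part (b) follows from (10) and (11), applied to $\chi_a/\min\chi_a$.

For (c), suppose that $x$ begins with a word $c$ of length $n$, where $r\mid n$. By (10), the ratio $\nu_x(\chi_a)/\nu_x(\chi_{a'})$ lies between the extreme values of $\chi_{ac}/\chi_{a'c}$. So it suffices to prove
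$$\big(1-(1-\theta_r)^{n/r}\big)\chi_{ac}(z)\chi_{a'c}(z')\le e^{I_r(u)}\chi_{ac}(z')\chi_{a'c}(z).$$

Expand $\chi_{ac}(z)\chi_{a'c}(z')$ as a sum over pairs $(W,W')$, and divide their last $n$ positions into blocks of length $r$. By (7), the pairs that agree on no block carry a fraction at most $(1-\theta_r)^{n/r}$ of the sum.

Write each remaining pair as $(W_1W_2W_3,\,W_1'W_2W_3')$, where $W_2$ is the rightmost block of agreement. Send it to $(W_1W_2W_3',\,W_1'W_2W_3)$, regarded as a term of $\chi_{ac}(z')\chi_{a'c}(z)$. This map is injective. The logarithms of the two weights differ by
$$(u_{W_1}-u_{W_1'})(W_2W_3z)-(u_{W_1}-u_{W_1'})(W_2W_3'z')\le I_r(u).\qquad∎$$

### The fixed point

For $v$ on $X$ put $\tilde v(x,y)=S_qv(y)$. For $f$ on $Y$ define
$$\mathcal R_fv=\tfrac1q\Lambda(qf+\tilde v).$$

**Proposition 10.** Let $f$ be real and Hölder. There is $C$ such that, for arbitrarily large $N$, there are a real $v\in\mathcal H_\epsilon(X)$ and $\lambda\in\mathbb R$ for which $u=qf+\tilde v$ satisfies (8) and $\mathcal R_fv=v+\lambda$.

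*Proof.* For $u=qf+\tilde v$ we have $I_n(u)\le qI_n(f)+I_{qn}(v)$. Put $C=1+(q+2)I_0(f)$. Fix $x^*\in X$ and consider real $v$ with
$$v(x^*)=0,\qquad I_0(v)\le2I_0(f),\qquad\operatorname{var}_0v\le\operatorname{var}_0f+I_0(f).\tag{12}$$
Then $I_0(u)\le C$, and $\operatorname{var}_0u$ is bounded in terms of $f$.

Whenever (8) holds, the map $v\mapsto\mathcal R_fv-\mathcal R_fv(x^*)$ preserves (12). The second condition is preserved by Lemma 9(a). For the third, $\log\chi_a(z)$ oscillates by at most $q\operatorname{var}_0f+I_0(v)$ as $a\in A$ and $z\in Y$ vary.

Put $\beta_i=C(3/4)^i$ and $r_0=1$. Given $r_i$, choose $r\ge r_i$ with $I_r(f)\le\beta_i/8$. Let $r_{i+1}>r_i$ be given by Lemma 9(c) with $\beta=\beta_i/8$. These numbers do not depend on $N$. Since $q\ge2$, under (8) and (12) we have
$$I_{r_i}(v)\le\beta_i\quad\Longrightarrow\quad I_{r_{i+1}}(\mathcal R_fv)\le\big(\tfrac18+\tfrac12+\tfrac18\big)\beta_i=\beta_{i+1}.$$

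Choose $j_0$ with $K'e^{-\kappa j_0/2}\le\delta$. Take $N=r_{i_0}$, with $i_0$ so large that $\beta_{i_0}\le\delta e^{-\kappa j_0}$ and $qI_{jN}(f)\le\delta e^{-2\kappa j}$ for all $j\ge1$. Let $\mathcal V$ be the set of $v$ satisfying (12) and
$$I_{r_i}(v)\le\beta_i\quad(i\ge0),\qquad I_{jN}(v)\le\delta e^{-\kappa j}\quad(j\ge1).$$
It is a nonempty compact convex subset of $C(X)$, and (8) holds for every $v\in\mathcal V$.

The normalized map preserves $\mathcal V$. Only the last family of inequalities remains to be checked. For $j\ge j_0$ it follows from Lemma 9(b). For $1\le j<j_0$ it follows from $I_N(\mathcal R_fv)\le\beta_{i_0}$. By (9), the map is a uniform limit of continuous maps on $\mathcal V$. Schauder's theorem gives a fixed point. ∎

**Proposition 11.** For complex $f'$ near $f$ in $E$, the solution continues holomorphically to a solution $(v',\lambda(f'))$. It satisfies
$$\operatorname{Re}\lambda(f')\le P(\operatorname{Re}f'),$$
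and $\lambda(f')=P(f')$ when $f'$ is real.

*Proof.* **Step 1: continuation of $\Lambda$.** The method is that of [Ru]. Put $\epsilon'=5\epsilon/4$. By (11), $\nu$ belongs to the space $\mathcal N$ of maps $X\to E^*$ with finite $\mathcal H_{\epsilon'}$-norm.

For $u'$ near $u$ in $E$, with associated operators $\mathcal L'$, consider the map
$$\nu'\longmapsto\Big(x\mapsto\frac{\nu'_{Tx}\circ\mathcal L'_{x_0}}{\nu'_{Tx}(\mathcal L'_{x_0}1)}\Big)$$
on the affine subspace $\{\nu'_x(1)=1\text{ for all }x\}$ of $\mathcal N$. It is holomorphic in $(u',\nu')$ near $(u,\nu)$, and it fixes $\nu$ when $u'=u$. Its derivative $\mathcal D$ in $\nu'$ at that point satisfies
$$(\mathcal D^n\dot\nu)_x=\dot\nu_{T^nx}\circ G_{n,x},\qquad G_{n,x}\phi=\frac{\mathcal L_{x|n}\phi-\nu_x(\phi)\chi_{x|n}}{\nu_{T^nx}(\chi_{x|n})}.$$
Let $N\mid n$. By (9), $\|G_{n,x}\|=O(e^{-3\epsilon n/2})$. By (9) and (11), $\|G_{n,x}-G_{n,x'}\|=O(e^{-3\epsilon(n+i)/2})$ if $x|(n+i)=x'|(n+i)$. Hence $\|\mathcal D^n\|=O(e^{\epsilon'n-3\epsilon n/2})$, and $\mathcal D$ has spectral radius less than 1.

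The implicit function theorem gives a fixed point $\nu'$ that is holomorphic in $u'$. So $\Lambda u'(x)=\log\nu'_{Tx}(\mathcal L'_{x_0}1)$ is holomorphic with values in $\mathcal H_{\epsilon'}(X)$, and
$$e^{S_n\Lambda u'(x)}=\nu'_{T^nx}(\mathcal L'_{x|n}1).\tag{13}$$
By local uniqueness, the construction commutes with complex conjugation.

**Step 2: continuation of the fixed point.** Since $q\ge2$, the map $v\mapsto\tilde v$ is bounded from $\mathcal H_\epsilon(X)$ to $E$. The inclusion $\mathcal H_{\epsilon'}\subset\mathcal H_\epsilon$ is compact. So the derivative $\mathcal K$ of $\mathcal R_f$ at $v$ is a compact operator on $\mathcal H_\epsilon(X)$.

We solve $\mathcal R_{f'}v'-v'-\lambda'=0$ with $v'(x^*)=0$. By the Fredholm alternative and the implicit function theorem, it suffices to show that $\mathcal Kg=g+c$, with $c$ constant, forces $g$ to be constant. We may assume that $g$ is real and $c\ge0$. Differentiating (13) gives
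$$S_n\mathcal Kg(x)=\tfrac1q\nu_x(S_n\tilde g)+O(1).\tag{14}$$

We use Mañé's lemma. Let $\beta$ be the largest integral of $g$ against a $T$-invariant probability, and put $b=-\sup_w(g-\beta)_w$. Comparison with periodic points shows that $b$ is finite. Also $\operatorname{var}_nb\le I_n(g)$, so $b\in\mathcal H_\epsilon$. By the definition of $b$,
$$g=\beta+b-b\circ T-g',\qquad g'\ge0.$$

Suppose $g'\not\equiv0$. Then $g'$ is bounded below by a positive constant on some cylinder. By (10), the law of the first $n$ letters under $\nu_x$ is a mixture of the laws $\pi_{x|n,z}$. So (7) and (14) give $S_n\mathcal Kg\le n(\beta-\theta)+O(1)$ for some $\theta>0$. This contradicts $\max S_n(g+c)\ge n\beta$.

Hence $g=\beta+b-b\circ T$. Regard $b$ also as a function of the second coordinate of $Y$. For $u'=u+s\tilde g$, the fixed point of Step 1 is $\nu'_x(\phi)=\nu_x(e^{sb}\phi)/\nu_x(e^{sb})$. Therefore
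$$\mathcal Kg=\beta+\tfrac1q(\hat b-\hat b\circ T),\qquad\hat b(x)=\nu_x(b).$$
Integration against an invariant measure gives $c=0$. Then $b-\hat b/q$ is continuous and $T$-invariant, hence constant. So $\operatorname{var}_0b\le\frac1q\operatorname{var}_0b$, and both $b$ and $g$ are constant.

**Step 3: comparison with $P$.** Put $f^\circ=\operatorname{Re}f'$, $v^\circ=\operatorname{Re}v'$ and $u'=qf'+\tilde v'$. Let $\bar w$ denote a point of $[w]$. Each function $e^{u'_W}$ has $E$-norm $O(\min|e^{u'_W}|)$. So (13) gives
$$q\big(S_nv^\circ(x)+n\operatorname{Re}\lambda(f')\big)\le\log\sum_{w\in A^{qn}}\exp\big(qS_nf^\circ(x,\bar w)+S_{qn}v^\circ(\bar w)\big)+O(1).\tag{15}$$
For real $f'$, the solution is real and (15) is an equality up to $O(1)$. Indeed, the functions $\mathcal L'_c1/\min\mathcal L'_c1$ are bounded in $E$, and $\nu'$ is uniformly close in $E^*$ to the family of probabilities $\nu$.

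Use the models with the single generator $q$. A pattern is a list of words $\omega^i$ of lengths $n_i=q^iL$, for $0\le i<j$. Put $y_i=\mathbb E_\rho S_{n_i}v^\circ(\bar\omega^i)/n_i$. Up to $o(1)$ as $j\to\infty$, the quantity $h(\rho)+e(\rho)(f^\circ)$ equals
$$\frac1j\sum_{i=0}^{j-2}\left(\frac{H(\omega^{i+1}\mid\omega^0,\dots,\omega^i)+q\,\mathbb E_\rho S_{n_i}f^\circ(\bar\omega^i,\bar\omega^{i+1})}{qn_i}+y_{i+1}-y_i\right),$$
because the added terms telescope.

Choose $\omega^{i+1}$ given $\omega^i$ with probabilities proportional to the terms of the sum in (15). Then each summand is at least $\operatorname{Re}\lambda(f')-O(1/L)$. For real $f'$, Gibbs' inequality shows that each summand is at most $\lambda(f')+O(1/L)$, for every $\rho$. Now apply (2). ∎

### Proof of Theorem B(2)

Since $N$ can be arbitrarily large, $E$ can be made to contain any given finite set of Hölder functions. So Proposition 11 gives the analyticity of $P$.

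Next we show that second derivatives are positive, by the argument used in Marcinkiewicz's theorem on characteristic functions. Let $f,g$ be real and Hölder, and suppose that $\mathcal M(g)$ is not a point. By Theorem A(1), $s\mapsto P(f+sg)$ is convex and not affine. Being analytic on $\mathbb R$, it is not affine near 0. Its continuation $p(z)=\lambda(f+zg)$ satisfies $\operatorname{Re}p(z)\le p(\operatorname{Re}z)$.

Suppose $p''(0)=0$. Then $p(z)=p(0)+p'(0)z+az^m+O(z^{m+1})$ with $a\ne0$ and $m\ge3$. There is a nonreal $\zeta$ with $|\zeta|=1$ and $a\zeta^m=|a|$. Letting $z\to0$ along the ray through $\zeta$ gives $|a|\le|a|\,|\operatorname{Re}\zeta|^m$, a contradiction. So $p''(0)>0$.

Let $\alpha$ be interior to $\mathcal M(\Phi)$, and put $\Psi(s,t)=P(\langle s,\Phi\rangle-t\psi)$. We have shown that the Hessian of $\Psi$ in $s$ is positive definite. Also $\partial_t\Psi\le-\min\psi<0$, and $\Psi(s,t)-\langle s,\alpha\rangle\to\infty$ as $|s|\to\infty$. By Theorem A(3), $t=\dim_\psi E_\Phi(\alpha)$ is determined by the system
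$$\Psi(s,t)=\langle s,\alpha\rangle,\qquad\nabla_s\Psi(s,t)=\alpha.$$
At the solution, its Jacobian determinant is $\pm\,\partial_t\Psi\cdot\det\operatorname{Hess}_s\Psi\ne0$. The analytic implicit function theorem completes the proof. ∎

### Proof of Theorem B(1)

Let $\mathcal J$ be the set of measures in the statement. For $\sigma$-invariant $\eta$ put
$$\mathfrak h_0(\eta)=\tfrac1q\big(h_\eta(\sigma)-h_{\eta_1}(T)\big)=\inf_n\tfrac1{qn}H_\eta\big(y_0\cdots y_{qn-1}\mid x_0\cdots x_{n-1}\big).$$
This function is affine and upper semicontinuous.

Let $f$ be Hölder, and take $u,v$ from Proposition 10. By (10), $\log\chi_{x|n}=S_n\Lambda u(x)+O(1)$. The relativized variational principle [LW] therefore says that, for each $T$-invariant probability $m$,
$$\max\{q\mathfrak h_0(\eta)+\eta(u):\eta\ \sigma\text{-invariant},\ \eta_1=m\}=m(\Lambda u)=q\,m(v)+qP(f).\tag{16}$$
For $\eta\in\mathcal J$ we have $\eta(\tilde v)=q\eta_1(v)$. Hence $\mathfrak h_0(\eta)+\eta(f)\le P(f)$ on $\mathcal J$.

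Send $m$ to the set of measures $\frac1q\sum_{i<q}T^i_*\eta_2$, where $\eta$ attains the maximum in (16). This correspondence has nonempty convex values and closed graph. By the Kakutani–Fan–Glicksberg theorem it has a fixed point, which gives some $\eta\in\mathcal J$ with $\mathfrak h_0(\eta)+\eta(f)=P(f)$.

So $P(f)=\max_{\eta\in\mathcal J}(\mathfrak h_0(\eta)+\eta(f))$ for Hölder $f$, and by density for all continuous $f$. Fenchel–Moreau duality gives $\mathcal M=\mathcal J$ and $\mathfrak h=\mathfrak h_0$ on this set. ∎

## 6. Triple averages: proof of Theorem C

The maps $n\mapsto\lfloor n/2\rfloor$ and $n\mapsto\lfloor n/3\rfloor$ commute. So the ancestors of an integer under these maps can carry the space-time diagram of a one-dimensional cellular automaton. We use the following result.

**Gács's theorem** [Ga]. There is a nearest-neighbour probabilistic cellular automaton on $\mathbb Z$, with finitely many states and strictly positive transition probabilities, that remembers a bit. That is, there are a function $b$ from states to $\{0,1\}$ and two initial configurations, indexed by $\iota\in\{0,1\}$, with the following property. Starting from configuration $\iota$, at every site and time, $b=\iota$ with probability at least $2/3$.

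### The potential

To $g=2^i3^{i'}$ attach the *cell* consisting of the sites $i-i'$ and $i-i'+1$ at time $i+i'+1$. The neighbours of these sites at the previous time form the cells $g/2$ and $g/3$. So the automaton is described by a positive kernel $p(c\mid c',c'')$ on a finite set $\mathcal C$ of cell states. Let $b(c)$ be the bit of the first site of the cell.

Let $M_c$ be the matrix $(p(c\mid c',c''))_{c',c''}$. Choose a strictly positive matrix $V$ so close to the identity that every $M_cV^{-1}$ is strictly positive. Let $r_0,r_1$ be positive probability vectors on $\{0,1\}$, to be chosen later.

Let $X$ be the full shift over $A=\mathcal C\times\mathcal C\times\{0,1\}$. For $a=(c,d,e)$, and letters $a',a''$ with first components $c',c''$, put
$$K_2(a,a')=(M_cV^{-1})(c',d)\,r_{b(c)}(e),\qquad K_3(a,a'')=V(d,c'').$$
Then $K(a\mid a',a'')=K_2(a,a')K_3(a,a'')$ is a positive probability kernel. Summing it over $d$ and $e$ gives $p(c\mid c',c'')$. Define
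$$\Phi(x,y,z)=-\frac12\sum_{i<2}\log K_2(y_i,x_0)-\frac13\sum_{i<3}\log K_3(z_i,x_0).$$
By Theorem A, the spectrum of $\Phi$ for $\psi=1$ is the concave function
$$D(\alpha)=\max\{\mathfrak h(\eta):\eta\in\mathcal M,\ \eta(\Phi)=\alpha\}.$$

### Upper bound

Uniformly in $x$,
$$\sum_{k\le N}\frac{\Phi_k(x)}k=-\sum_{1\le n<N}\frac{\log K(x_n\mid x_{\lfloor n/2\rfloor},x_{\lfloor n/3\rfloor})}{n+1}+O(1).$$
By Gibbs' inequality, $H_{n+1}(\mu)-H_n(\mu)$ is at most the $\mu$-mean of $-\log K(x_n\mid x_{\lfloor n/2\rfloor},x_{\lfloor n/3\rfloor})$. So (1) gives $P(-\Phi)\le0$. Hence $D(\alpha)\le\alpha$ for all $\alpha\in\mathcal M(\Phi)$.

### Two phases

Use the models with generators $2,3$ and $L=6^j$. Fix $\iota\in\{0,1\}$. We define random words $\omega_g$ of length $gL$ for all $g=2^i3^{i'}$ with $i,i'<j$ and $i+i'\ge-1$. Negative exponents are allowed here, and $gL$ is always an integer.

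If $i+i'=-1$, let $\omega_g$ repeat a fixed letter whose first component is the state of cell $g$ in the initial configuration $\iota$. Generate the other words in increasing order of $g$. Given the earlier words, the letters $\omega_g(n)$ are independent, with laws
$$K\big(\,\cdot\mid\omega_{g/2}(\lfloor n/2\rfloor),\ \omega_{g/3}(\lfloor n/3\rfloor)\big).$$
Let $\rho_j^\iota$ be the law of $(\omega_g)_{g\in F}$.

The ancestors of the position $(g,n)$ are the positions $(g/g',\lfloor n/g'\rfloor)$, where $g'$ is an integer of the form $2^i3^{i'}$. There is exactly one for each cell in the backward cone of $g$. Their first components therefore have the law of the automaton on that cone. So every letter of every $\omega_g$, $g\in F$, has bit $\iota$ with probability at least $2/3$.

If $g$, $g/2$ and $g/3$ all lie in $F$, then
$$H(\omega_g\mid\omega_{<g})=-\sum_{n<gL}\mathbb E\log K\big(\omega_g(n)\mid\omega_{g/2}(\lfloor n/2\rfloor),\omega_{g/3}(\lfloor n/3\rfloor)\big).$$
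Divide by $gL$, split $\log K=\log K_2+\log K_3$, and average over $g$. This gives
$$h(\rho_j^\iota)=e(\rho_j^\iota)(\Phi)+O(1/j).$$

The first two components of the letters have a law that does not depend on $r_0,r_1$. So along a suitable subsequence of $j$, chosen independently of $r_0,r_1$, the number $h(\rho_j^\iota)$ converges to
$$\alpha_\iota=\alpha'_\iota+(1-\beta_\iota)H(r_0)+\beta_\iota H(r_1).$$
Here $\alpha'_\iota$ is the contribution of the first two components, and $\beta_\iota$ is the limiting mean frequency of the bit 1. Neither depends on $r_0,r_1$, and $\beta_0\le1/3<2/3\le\beta_1$. We can therefore choose $r_0,r_1$ so that $\alpha_0\ne\alpha_1$.

By (5), any limit point $\eta^\iota$ of $e(\rho_j^\iota)$ along this subsequence satisfies $\mathfrak h(\eta^\iota)\ge\eta^\iota(\Phi)=\alpha_\iota$. By concavity and the upper bound, $D(\alpha)=\alpha$ between $\alpha_0$ and $\alpha_1$. Also $P(s\Phi)\ge(1+s)\alpha_\iota$ for both values of $\iota$, with equality at $s=-1$. So $s\mapsto P(s\Phi)$ is not differentiable at $-1$.

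Finally, apply (5) to the uniform laws on $\Omega$. It shows that $\mathcal M(\Phi)$ contains the mean $\alpha_*$ of $-\log K$ over $A^3$. Since the automaton remembers a bit, $K$ is not constant, so Jensen's inequality gives $\alpha_*>\log|A|$. If $D$ were analytic on the interior of $\mathcal M(\Phi)$, it would equal $\alpha$ throughout that interior. Near $\alpha_*$ this contradicts $D\le\log|A|$. ∎
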